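\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\def\ee{\mathrm{e}}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\hP{\widehat{\mathbf P}}
\def\hE{\widehat{\mathbf E}}
\def\up{\mathsf{e}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cY{\mathcal{Y}}
\def\cB{\mathcal{B}}
\def\ind{\mathbf{1}}

\title[Biased walk on planar percolation clusters]{Limit laws for the biased random walk on planar percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\slshape\bfseries Abstract.} We consider the biased random walk on the infinite cluster of supercritical bond percolation on $\Z^2$. Fribergh and Hammond identified the exponent $\gamma$ that governs its slowdown, and left the limit laws open. We find the exact tail of the regeneration times for every $p>1/2$ and every bias. When the bias has irrational slope, this gives an inverse stable scaling limit for $\gamma<1$ and stable fluctuations for $1<\gamma<2$. When the slope is rational, limits exist along geometric subsequences, and for strong bias the full sequence does not converge. At the critical bias the displacement is of order $n/\log n$, so the speed is zero.}

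\section{Introduction}

The biased random walk on a percolation cluster was proposed in the early eighties as a model of transport in a disordered medium under an external field \cite{BD}. A strong field was predicted to stop the flow, because it pushes the particle into dead ends. Berger, Gantert and Peres \cite{BGP} in the plane, and Sznitman \cite{Sz} in all dimensions, proved that the speed is positive for weak bias and zero for strong bias. Fribergh and Hammond \cite{FH} then showed that the transition is sharp. They found an exponent $\gamma$ such that the speed is positive for $\gamma>1$, the displacement is $n^{\gamma+o(1)}$ for $\gamma\le1$, and the fluctuations are Gaussian for $\gamma>2$. Bowditch and Croydon \cite{BC} obtained the polynomial order of the fluctuations for $1<\gamma<2$. It is conjectured in \cite{FH} that the speed vanishes at $\gamma=1$. Stable limits are expected when the direction of the bias is irrational, and log-periodic oscillations when it is rational \cite{FH,Ha,BF}.

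This article addresses these questions on $\Z^2$, where to our knowledge no limit law was known for $\gamma\le2$. We use the method that Enriquez, Sabot, Tournier and Zindy \cite{ESTZ}, following \cite{ESZ}, developed for random walks in random environment on $\Z$. A long delay is attributed to one deep valley of the potential. The time spent there is an exponential variable whose mean is a mass, carried by the bottom of the valley, times a resistance, carried by its top. The tail of this product is then found by renewal theory. In the plane a valley has two long walls that must avoid each other, and the walk enters it through a wide mouth. The new point is that valleys must be counted with a weight equal to the width of their mouth, and that this width is a martingale. This makes the count converge without any local limit theorem.

Some related works should be mentioned. Limit theorems are known on Galton--Watson trees \cite{BFGH,Ha} and among heavy-tailed conductances \cite{FK}, and the order $n/\log n$ was found for a one-dimensional percolation model in \cite{LM}. The picture of a planar trap with two separating walls appears in \cite{FH}. The comparison of two dual clusters with non-intersecting random walks is due to Campanino, Ioffe and Louidor \cite{CIL}, who studied finite connections along an axis. Sharp estimates on finite connections in dimension three and higher, where traps are narrow, were obtained recently in \cite{FH2,AK}. Our two main external inputs are an exit estimate from \cite{FH} and the Ornstein--Zernike theory of subcritical clusters \cite{CI,CIV}.

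The results are stated in Section \ref{s:results}. Section \ref{s:valleys} defines the valleys and outlines the proof, which takes up the remaining sections.

\section{Notations and main results}\label{s:results}

Fix $p\in(1/2,1)$, a strength $\lambda>0$ and a unit vector $\vec\ell\in\mathbb R^2$. Let $P$ be bond percolation with parameter $p$ on $\Z^2$, and $\cI$ its infinite open cluster. Put
\[
\beta:=2\lambda,\qquad V(x):=-x\cdot\vec\ell .
\]
An open edge $[x,y]$ has conductance $c(x,y):=\ee^{-\beta(V(x)+V(y))/2}$, and a closed edge has conductance $0$. Let $\pi(x):=\sum_yc(x,y)$. Under $P_{x,\omega}$, the walk $(X_n)$ starts from $x$ and jumps from $y$ to $z$ with probability $c(y,z)/\pi(y)$. The annealed law is $\bP:=P(\mathrm d\omega\,|\,0\in\cI)P_{0,\omega}$. By \cite{Sz}, $V(X_n)\to-\infty$ almost surely.

An edge of the dual lattice is \emph{present} if it crosses a closed edge. Dual paths and dual clusters are made of present edges. They are subcritical, and we denote by $\xi$ their inverse correlation length, which is a norm on $\mathbb R^2$. The exponent of \cite{FH} is
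\[
\gamma:=\zeta/\beta,\qquad\text{where }\ \zeta:=2\min\{\xi(x):V(x)=1\}.
\]
We call $\vec\ell$ \emph{rational} if $V(\Z^2)=d\Z$ for some $d>0$, and \emph{irrational} otherwise.

Regeneration times cut the trajectory into i.i.d.\ blocks, see Subsection \ref{ss:regen}. Let $T$ be the duration of a block and $\bar x$ its mean displacement, which satisfies $\bar x\cdot\vec\ell>0$.

\begin{theorem}\label{t:tail}
There is a continuous function $\Theta:(0,\infty)\to(0,\infty)$ such that
\[
\bP(T>t)\sim\Theta(t)\,t^{-\gamma},\qquad t\to\infty .
\]
If $\vec\ell$ is irrational, then $\Theta$ is constant. If $\vec\ell$ is rational, then $\Theta(\ee^{\beta d}t)=\Theta(t)$, and $\Theta$ is not constant when $\lambda\ge\lambda_0(p,\vec\ell)$.
\end{theorem}

Let $\bar\Theta$ be the mean value of $u\mapsto\Theta(\ee^u)$. For $\gamma>1$ the velocity is $v:=\bar x/\bE[T]$. For $\gamma<1$, let $(E_s)$ be the inverse of the subordinator with Laplace exponent $u^\gamma$. For $1<\gamma<2$, let $\mathcal S_\gamma$ be the stable variable with characteristic function $\exp((-iu)^\gamma)$.

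\begin{theorem}\label{t:main}
The following limits hold in law under $\bP$ as $n\to\infty$.
\begin{itemize}
\item If $\gamma<1$ and $\vec\ell$ is irrational, then, for the locally uniform topology,
\[
\Big(\frac{X_{\lfloor ns\rfloor}}{n^\gamma}\Big)_{s\ge0}\longrightarrow\Big(\frac{E_s}{\bar\Theta\,\Gamma(1-\gamma)}\,\bar x\Big)_{s\ge0}.
\]
\item If $\gamma=1$, then $\frac{\log n}{n}X_n\to\bar x/\bar\Theta$ for every $\vec\ell$. Moreover $X_n/n\to0$ almost surely.
\item If $1<\gamma<2$ and $\vec\ell$ is irrational, then
\[
\frac{X_n-nv}{n^{1/\gamma}}\longrightarrow-\Big(\frac{-\bar\Theta\,\Gamma(1-\gamma)}{\bE[T]}\Big)^{1/\gamma}\mathcal S_\gamma\,v .
\]
\item If $\gamma=2$, then $(X_n-nv)/\sqrt{n\log n}\to\mathcal G v$ for every $\vec\ell$, where $\mathcal G$ is a centered Gaussian variable of variance $\bar\Theta/\bE[T]$.
\end{itemize}
Now let $\vec\ell$ be rational. For $s>0$, let $\Pi_s$ be the L\'evy measure on $(0,\infty)$ with tail $\Theta(sx)x^{-\gamma}$.
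\begin{itemize}
\item If $\gamma<1$ and $n_k\sim s\ee^{\beta dk}$, then $X_{n_k}/n_k^\gamma\to E\bar x$, where $E$ is the passage time above $1$ of the driftless subordinator with L\'evy measure $\Pi_s$. The full sequence $X_n/n^\gamma$ does not converge in law when $\lambda$ is large.
\item If $1<\gamma<2$ and $n_k^{1/\gamma}\sim s\ee^{\beta dk}$, then $(X_{n_k}-n_kv)/n_k^{1/\gamma}\to-\mathcal Sv$, where $\mathcal S$ is centered and infinitely divisible, with L\'evy measure $\Pi_s/\bE[T]$ and no Gaussian part.
\end{itemize}
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item The proof gives an expression for $\Theta$, see \eqref{e:Theta} and \eqref{e:const}.
\item For rational $\vec\ell$ and $\lambda<\lambda_0$, we do not decide whether $\Theta$ is constant.
\end{itemize}
\end{remarks}

Below, $c$ and $C$ are positive constants that may vary between occurrences, and $B(x,r)$ is a Euclidean ball.

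\section{Planar valleys -- Proof sketch}\label{s:valleys}

\subsection{The potential}
We think of $V$ as a height, so that the walk drifts downwards. When we speak of the lowest or highest vertex of a set, ties are broken lexicographically. Let $\up$ be a unit lattice vector maximizing $V$, and let $\alpha:=V(\up)\in[1/\sqrt2,1]$. For $y>V(x)$, let $S_x(y)$ be the set of vertices joined to $x$ by an open path in $\{V<y\}$. We say that $S_x(y)$ \emph{reaches} $y$ if an open edge joins it to $\{V\ge y\}$.

The \emph{ray} is the half-line $\{-s\up:s\ge0\}$. The edges of the dual lattice that cross it are the \emph{slit edges}. Let $[a_1,a_2]$ be the one that crosses $[0,-\up]$, with $a_1$ on the left when $V$ points up.

A \emph{cup of height} $y\ge1$ consists of the edge $[a_1,a_2]$, which must be present, and of two disjoint self-avoiding dual paths $\Lambda_1,\Lambda_2$, without slit edges, from $a_1$ and $a_2$ to $\{V\ge y\}$. Stop these paths when they first meet the line $\{V=y\}$. They are then disjoint crosscuts of the slit half-plane, so the end of $\Lambda_1$ is to the left of the end of $\Lambda_2$. Joining the two ends by a segment gives a Jordan curve that crosses the ray once. Its interior, the \emph{inside} of the cup, therefore contains $0$ and all of $S_0(y)$. Define
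\[
A_y:=\{\text{there is a cup of height $y$, and $0$ is the lowest vertex of }S_0(y)\}.
\]
These events decrease with $y$.

\begin{lemma}\label{l:cup}
Let $y\ge2$. If $S_0(y)$ is finite, reaches $y$ and has lowest vertex $0$, then $A_{y-1}$ holds.
\end{lemma}

\begin{proof}
The edges between $S_0(y)$ and the infinite component of its complement are crossed by a simple circuit of the dual lattice, which we call the \emph{contour} of $S_0(y)$. An edge of the contour is present unless it crosses an edge ending in $\{V\ge y\}$, and in that case it lies in $\{V>y-1\}$. There is at least one edge of the latter kind. The only slit edge of the contour is $[a_1,a_2]$. Follow the contour from $a_1$ and from $a_2$ until it enters $\{V\ge y-1\}$.
\end{proof}

\subsection{The deep valleys}
To a large time $t$ we attach the scales
\[
h:=\frac{\log t}{\beta},\quad h_t:=h-\frac{83}{\beta}\log h,\quad K:=(\log h)^2,\quad N:=h^{20},\quad D:=B(0,h^{22}).
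\]
A quantity is \emph{negligible} if it is $O(t^{-\gamma}h^{-q})$ for every $q$. For instance $t^{-\gamma}h^C\ee^{-cK}$ is negligible.

\begin{definition}
A vertex $b\in\cI$ is a \emph{bottom} if the environment translated by $-b$ belongs to $A_{h_t}$. Its \emph{deep valley} is $S_b:=S_b(V(b)+h_t)$. We let $R_b$ be the effective resistance between $b$ and the complement of $b+D$, and
\[
Z_b:=\pi(S_b)R_b .
\]
\end{definition}

The variable $Z_b$ plays the part of the product $M_1M_2\ee^H$ of \cite{ESTZ}.

\subsection{Proof sketch}
A block lasts longer than $t$ essentially only if it visits a bottom $b$, and its duration is then close to an exponential variable of mean $Z_b$. Section \ref{s:walls} represents the two walls of a valley by independent dual clusters, each of which is a directed random walk of small pieces. Section \ref{s:width} shows that the expected distance between the walls, on the event that the valley is still intact, has a positive limit. Section \ref{s:occupation} shows that the walk visits $b$ essentially when it passes between the tips of the walls. It also shows that $1/R_b$ is the sum of two local conductances, one at each tip. Hence $\ee^{-t/Z_b}$ factorizes, and the renewal theorem applies to each wall separately. Section \ref{s:proof} puts these facts together.

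\section{Preliminaries}

\subsection{Quenched formulas}
We refer to \cite{LP} for electrical networks. Let $\cE(f):=\sum c(x,y)(f(x)-f(y))^2$, where the sum is over edges. Stop the walk when it leaves $D$, let $\cL_y$ be its number of visits to $y$, and let $g(x,y):=E_{x,\omega}[\cL_y]/\pi(y)$ for $x,y\in D\cap\cI$. The kernel $g$ is symmetric, $g(x,y)\le g(y,y)$, and $g(y,y)$ is the resistance between $y$ and $D^c$. The function
\[
\psi(x):=P_{x,\omega}(X\text{ visits $0$ before leaving }D)
\]
minimizes $\cE$ among the functions equal to $1$ at $0$ and to $0$ off $D$, and $\cE(\psi)=1/R_0$. Suppose that $x$ and $y$ are joined in $\{V<a\}$ by an open path whose edges touch $D$. Then the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:path}
(f(x)-f(y))^2\le C|D|\ee^{\beta a}\cE(f)\quad\text{for all }f,
\end{equation}
so the resistance between $x$ and $y$ is at most $C|D|\ee^{\beta a}$.

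Let $r(y):=g(y,y)+g(0,0)-2g(0,y)$ be the resistance between $0$ and $y$ when $D^c$ is wired. By the Markov property, the left-hand side below is at most $2g(x,y)(g(y,y)-g(0,y))+2g(x,0)(g(0,0)-g(0,y))$. Hence
\begin{equation}\label{e:kac}
E_{x,\omega}\Big[\Big(\frac{\cL_y}{\pi(y)}-\frac{\cL_0}{\pi(0)}\Big)^2\Big]\le2r(y)\big(R_0+r(y)\big).
\end{equation}

\subsection{Regeneration times}\label{ss:regen}
Let $U_L$ be the rectangle centered at $0$ with half-height $L$ in the direction $\vec\ell$ and half-width $L^6$. The dynamic renormalization theorem of \cite[Section 1.5]{FH} states that
\begin{equation}\label{e:FH}
\bP(X\text{ does not leave $U_L$ through its lower side})\le C\ee^{-cL}.
\end{equation}
Finite open clusters have diameters with exponential tails. So \eqref{e:FH} still holds if we only condition $0$ to be connected to the complement of $U_L$.

We use a variant of the regeneration times of \cite{SZ,Sz}. A time $m\ge2$ is \emph{fresh} if $X_m=X_{m-1}-\up=X_{m-2}-2\up$ and $V(X_j)\ge V(X_{m-2})$ for all $j\le m-2$. It is a \emph{regeneration time} if in addition $V(X_j)<V(X_m)$ for all $j>m$. Let $\tau_1<\tau_2<\cdots$ be these times, and $\tau_0:=0$. The $k$-th \emph{block} is the trajectory during $[\tau_k,\tau_{k+1})$. Distinct blocks visit disjoint sets of vertices, and $V(X_{\tau_{k+1}})\le V(X_{\tau_k})-\alpha$. Let $\Delta_k$ be the diameter of $\{X_j:\tau_k\le j\le\tau_{k+1}\}$.

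\begin{lemma}\label{l:regen}
Under $\bP$ all the $\tau_k$ are finite. The paths $(X_{\tau_k+j}-X_{\tau_k})_{0\le j\le\tau_{k+1}-\tau_k}$ are independent, and identically distributed for $k\ge1$. Moreover $\bP(\Delta_k>u)\le C\exp(-cu^{1/18})$.
\end{lemma}

The proof follows standard lines and is given in the Appendix.

\subsection{Renewal structure of a dual cluster}
Consider the convex cone
\[
\cY:=\{x:\ V(x)\ge\tfrac34\alpha\,\xi(x)/\xi(\up)\}.
\]
It contains $\up$ in its interior. Its nonzero lattice points satisfy $\xi(x)\ge\xi(\up)$, hence $V(x)\ge3\alpha/4>1/2$. In particular no lattice edge joins $\cY\setminus\{0\}$ to $-\cY\setminus\{0\}$.

Let $\cC$ be the dual cluster of a dual vertex $a$, and let $z$ be its highest vertex, called its \emph{tip}. A vertex $s\in\cC$ is a \emph{cone point} if $\cC\subset(s+\cY)\cup(s-\cY)$, $a\in s-\cY$ and $z\in s+\cY$. The line $\{V=V(s)\}$ then meets $\cC$ only at $s$. If there are cone points, cutting $\cC$ at all of them gives an initial piece $\cC^{\rm in}$, irreducible pieces $\cC^1,\dots,\cC^k$ with $k\ge0$, and a final piece $\cC^{\rm fi}$. Pieces are considered up to translation.

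\begin{proposition}[\cite{CI}, {\cite[Sections 1.2 and 2]{CIV}}]\label{p:OZ}
There are finite measures $\nu_{\rm in},\nu_{\rm fi}$ on initial and final pieces, and a probability measure $\nu$ on irreducible pieces, such that the above cluster has probability
\begin{equation}\label{e:OZ}
\ee^{-\zeta V(z-a)/2}\,\nu_{\rm in}(\cC^{\rm in})\,\nu(\cC^1)\cdots\nu(\cC^k)\,\nu_{\rm fi}(\cC^{\rm fi}).
\end{equation}
These measures charge every piece, and under each of them the diameter has an exponential moment. The probability that $V(z-a)\ge y$ and that there is no cone point is at most $C\ee^{-(\zeta/2+c)y}$.
\end{proposition}

This is the Ornstein--Zernike decomposition for the linear form $\zeta V/2$, which has dual norm $1$ with respect to $\xi$. The cone only has to contain a lattice direction in its interior. The product form is exact because edges are independent and the two halves of the double cone are not adjacent. The decomposition is usually stated for an arbitrary marked vertex $z$. Requiring $z$ to be the tip only restricts the final piece. Exponential moments pass from the displacement of a piece to its diameter by subcritical exponential decay.

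Let $\eta\in\cY$ be the displacement of a piece of law $\nu$, and $\mu:=\nu[V(\eta)]$. The support of $\eta$ generates $\Z^2$. Indeed, the edge $\up$ is an irreducible piece. For large $j$, the path made of $j$ steps $\up$, one sideways step and $j$ steps $\up$ is a concatenation of irreducible pieces. Let $\phi$ be the linear form that has $\nu[\phi(\eta)]=0$ and measures length from left to right on $\{V=0\}$. Then $\phi(\eta)$ has positive variance, and the map $(\phi,V)$ preserves area.

Since $V(\eta)>1/2$, summing \eqref{e:OZ} gives, for $1\le K\le y$,
\begin{equation}\label{e:arm}
\begin{gathered}
P(V(z-a)\ge y)\le C\ee^{-\zeta y/2},\\
P(V(z-a)\ge y,\ \text{no cone point or a piece of diameter}>K)\le Cy^2\ee^{-\zeta y/2-cK}.
\end{gathered}
\end{equation}
None of these objects depends on $\beta$.

\section{The two walls of a valley}\label{s:walls}

\subsection{Reduction to independent walls}
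Let $\cC_1\ni a_1$ and $\cC_2\ni a_2$ be connected subgraphs of the dual lattice, called \emph{walls}, and let $\omega_0$ be a configuration. Let $\cC_1'$ be the component of $a_1$ in $\cC_1$ deprived of its slit edges. We build $\omega$ from $\omega_0$ in two steps.
\begin{enumerate}
\item Make the edges of $\cC_2$ present, and all other edges touching $\cC_2$ absent.
\item Make the edges of $\cC_1'$ present, and all other non-slit edges touching $\cC_1'$ absent.
\end{enumerate}
Under $\mathbf P$, let $\cC_1,\cC_2,\omega_0$ be independent, with $\cC_i$ distributed as the dual cluster of $a_i$ and $\omega_0$ of law $P$. Let $z_i$ be the tip of $\cC_i$.

\begin{lemma}\label{l:glue}
Under $\mathbf P$ the configuration $\omega$ has law $P$. If $a_2\notin\cC_1'$, every cup of $\omega$ has $\Lambda_i\subset\cC_i$ for $i=1,2$. On $A_y\cap\{0\in\cI\}$ we have $a_2\notin\cC_1'$, and hence $\min_iV(z_i)\ge y$.
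\end{lemma}

\begin{proof}
Step (1) produces a configuration of law $P$ independent of $\cC_1'$. Step (2) imposes on it a sample of the cluster of $a_1$ in the lattice without slit edges, which again gives the law $P$. Clearly $\Lambda_1\subset\cC_1'$. If $a_2\notin\cC_1'$, a dual path from $a_2$ without slit edges avoids $\cC_1'$. It is thus unaffected by step (2), and lies in $\cC_2$. Finally, if $a_2\in\cC_1'$ and $[a_1,a_2]$ is present, some dual circuit crosses the ray exactly once, so that $0\notin\cI$.
\end{proof}

\subsection{Thin walls}
This subsection is deterministic, and $K$ and $\varrho$ are arbitrary large numbers. The walls are finite or infinite concatenations of pieces. We call $(\cC_1,\cC_2,\omega_0)$ \emph{thin} if every piece meeting $B(0,2\varrho)$, and every dual cluster of $\omega_0$ meeting or surrounding this ball, has diameter at most $K$. We assume this until the end of the section. The walls then lie in $\{V\ge-K-1\}$. By the cone condition, two points of the same wall in $B(0,2\varrho)$ satisfy
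\begin{equation}\label{e:cone}
|x-x'|\le C\big(|V(x)-V(x')|+K\big).
\end{equation}

\begin{lemma}\label{l:thin}
There are constants $C_0$ and $C_1$ with the following properties.
\begin{itemize}
\item[(i)] A dual path of $\omega$ in $B(0,2\varrho)\setminus B(0,C_0K)$ of diameter larger than $K$ lies in one wall. If the walls lie in $B(0,\varrho)$, every finite open cluster meeting $B(0,\varrho)$ has diameter at most $C_1K$.
\item[(ii)] If $S_x(y)$ and $S_{x'}(y)$ lie in $B(0,\varrho)$ and reach $y$, and if $V(x),V(x')\le y-C_1K$, then $S_x(y)=S_{x'}(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{e:cone}, no slit edge touches $\cC_1$ outside $B(0,C_0K)$. A dual path avoiding this ball therefore lies in $\cC_1'$ or avoids it. In the second case it lies in $\cC_2$ or in a dual cluster of $\omega_0$. This proves the first claim. A self-avoiding path in a wall cannot cross the level of a cone point twice. So a simple dual circuit around a point of $B(0,\varrho)$ lies in one piece, in one cluster of $\omega_0$, or in $B(0,CK)$. This proves the second claim.

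(ii) Suppose the two sets differ. Each contains an open crossing of the strip $\{y-C_1K\le V\le y-1\}$. Each lies outside the contour of the other, because it reaches $y$. The contours are present in the strip, and they separate the two crossings from each other and from the ends of the strip. We get three disjoint dual crossings: on the left, in between and on the right. If $C_1$ is large, the strip contains a strip of height $4K$ that avoids $B(0,C_0K)$. By (i), two of the three crossings run through this smaller strip in the same wall. They then share a cone point, a contradiction.
\end{proof}

\begin{lemma}\label{l:valley}
There is a constant $C_2$ such that the following holds on $A_y$ when $C_2K\le y\le\varrho/C_2$.
\begin{itemize}
\item[(i)] We have $a_2\notin\cC_1'$, and $S_0(y)$ reaches $y$.
\item[(ii)] Every $x\in S_0(y)$ has $|x|\le C(V(x)+K)$, and $\ee^{-\beta\alpha/2}\le\pi(S_0(y))\le CK$, with $C$ uniform in $\beta\ge1$. If $C_2K\le y'\le y$, then $S_0(y)\setminus S_0(y')\subset\{V>y'-C_1K\}$.
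\item[(iii)] Let $y\le y'\le\varrho/C_2$. If both walls meet $\{V\ge y'\}$ and they are disjoint in $\{y-2K\le V\le y'+2\}$, then $A_{y'}$ holds.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $a_2\in\cC_1'$, both paths of the cup lie in $\cC_1$ and share a cone point, which is impossible. If $S_0(y)$ did not reach $y$, its whole contour would be present and would put $a_2$ in $\cC_1'$.

(ii) A point inside the cup lies between two points of the cup at the same level, so the first bound follows from \eqref{e:cone}. An open edge at $x\in S_0(y)$ has its midpoint at level at least $(V(x)-1/2)^+$. Summing over levels gives $\pi(S_0(y))\le CK$. The lower bound holds because $0$ has an open edge. The last claim is Lemma \ref{l:thin}(ii) at level $y'$.

(iii) The path $\Lambda_i$ goes through the last cone point of $\cC_i$ below level $y$. Continue it from there, inside $\cC_i$, until it enters $\{V\ge y'\}$. For $i=1$ the continuation lies in $\cC_1'$. For $i=2$ it avoids $\cC_1$, so it is present in $\omega$. This gives a cup of height $y'$. If $x\in S_0(y')$ were lower than $0$, then $S_x(y)$ and $S_0(y)$ would contradict Lemma \ref{l:thin}(ii).
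\end{proof}

\section{The width of a valley}\label{s:width}

Under $\hP$, let $\omega_0$ have law $P$ and let the walls be infinite, the three being independent. Each wall has an initial piece of law $\nu_{\rm in}/|\nu_{\rm in}|$, followed by i.i.d.\ pieces of law $\nu$. Let $s_i(y)$ be the first cone point of $\cC_i$ in $\{V\ge y+3\}$, and define the \emph{width}
\[
W_y:=\phi(s_2(y))-\phi(s_1(y)),\qquad y=0,1,2,\dots
\]
On $A_y$, let $M_y$ be $\pi(S_0(y))$ truncated to the interval $[\ee^{-\beta\alpha/2},(\log y)^3]$. Both $A_y$ and $M_y$ are determined by the walls up to $s_1(y),s_2(y)$ and by $\omega_0$ below level $y+2$. By Wald's identity, $(W_y)$ is a martingale for the filtration generated by these data, and $\hE[W_y^2]\le C(y+1)$.

\begin{proposition}\label{p:width}
We have $\hP(A_y)+\hE[W_y^-;A_y]\le Cy^{-1/5}$. Fix $q>0$. If $|f(m)|+|mf'(m)|\le1+m^q$, the limit
\[
\cB(f):=\lim_{y\to\infty}\hE[W_yf(M_y);A_y]
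\]
exists. The convergence is uniform in $f$, and also in $\beta\ge1$. Moreover $\cB(1)>0$.
\end{proposition}

\begin{proof}
In this proof we take $K=(\log y)^2$ and $\varrho=y^2$. The triple fails to be thin with probability smaller than any power of $1/y$. By the Cauchy--Schwarz inequality this event contributes $O(1/y)$ to each expectation below. On a thin triple,\begin{equation}\label{e:W}
|W_{j+1}-W_j|\le CK,\qquad W_j\ge-CK\ \text{on }A_j,\qquad W_j\le CK\ \text{on }A_j\setminus A_{j+1}
\end{equation}
for all $j\le2y$. For $j\le C_2K$, and for the first bound, this follows from \eqref{e:cone}. The second bound comes from \eqref{e:cone} and the order of the ends of $\Lambda_1$ and $\Lambda_2$. The third comes from \eqref{e:cone} and Lemma \ref{l:valley}(iii).

Stop $W$ when it leaves $[-CK,y^{1/4}]$, or at $y$ if this comes first. By optional stopping, it leaves through the top with probability at most $CKy^{-1/4}$. Consider a stretch of $\lceil\sqrt y\rceil$ levels whose initial overshoots are at most $K$. By the central limit theorem, $W$ moves by more than $2y^{1/4}$ over this stretch with conditional probability at least $c$. So it stays in the interval up to level $y$ with probability $O(1/y)$. By \eqref{e:W},
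\begin{equation}\label{e:PA}
\hP(A_y)\le CKy^{-1/4},
\end{equation}
and the first claim follows.

For $y\le y'\le2y$, the martingale property gives
\begin{equation}\label{e:cauchy}
\hE[W_yf(M_y);A_y]-\hE[W_{y'}f(M_y);A_{y'}]=\sum_{j=y}^{y'-1}\hE[W_{j+1}f(M_y);A_j\setminus A_{j+1}].
\end{equation}
By \eqref{e:W} and \eqref{e:PA} this is $O(y^{-1/5})$. By Lemma \ref{l:valley}(ii), $|\log(M_{y'}/M_y)|\le Cy^2\ee^{-\beta y/2}$ on $A_{y'}$ for a thin triple. So we may replace $f(M_y)$ by $f(M_{y'})$ in the second term. Summing over dyadic values of $y$ proves the convergence and its uniformity.

It remains to prove positivity. Fix a large $j_0$. Let $H_k$ be the event that, up to $s_i(k)$, the wall $\cC_i$ is the staircase from $a_i$ that alternates $j_0$ steps $\up$ with one step away from the other wall, the edge $[a_1,a_2]$ being added to $\cC_2$. These staircases have pieces of bounded diameter, and $\hP(H_k)>0$. On $H_k$ the event $A_k$ holds and $ck\le W_k\le Ck$. The arguments above apply to $\hP(\cdot\,|H_k)$ for $y\ge k$, with constants independent of $k$. The only change is that the bound in \eqref{e:PA} becomes $C(k+K)y^{-1/4}$. Summing \eqref{e:cauchy} with $f=1$ over $y=2^jk$ gives
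\begin{align*}
\lim_y\hE[W_y;A_y\,|\,H_k]&\ge ck-C-C\sum_{y=2^jk}(\log y)^2\min\big(1,(k+\log^2y)y^{-1/4}\big)\\
&\ge ck-C(\log k)^3 .
\end{align*}
This is positive for large $k$. Since $\hE[W_y^-;A_y]\to0$, we obtain $\cB(1)>0$.
\end{proof}

\section{Occupation time of a deep valley}\label{s:occupation}

We return to the law $\mathbf P$ and to the scales of Section \ref{s:valleys}, with $\varrho=h^{22}$ and $t$ large.

\subsection{Good environments}
Let $G_0$ be the event that both walls have cone points, that all their pieces have diameter at most $K$, and that $h_t\le V(z_i)\le h+K$. Let $G\subset G_0$ be the event that, in addition:
\begin{itemize}
\item the triple is thin;
\item with $L=\lceil4K^2\rceil$, for each $x\in D$ connected in $\omega_0$ to the complement of $x+U_L$, the walk from $x$ in $\omega_0$ leaves $x+U_L$ through its lower side with probability at least $1-\ee^{-K}$.
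\end{itemize}
By subcriticality, \eqref{e:FH} and Markov's inequality, the conditions on $\omega_0$ fail with probability at most $C|D|\ee^{-cK}$. With \eqref{e:arm} and independence, this gives
\begin{equation}\label{e:good}
\mathbf P\big(\min_iV(z_i)\ge h_t\big)\le t^{-\gamma}h^C,\qquad\mathbf P\big(\min_iV(z_i)\ge h_t;\,G^c\big)\text{ is negligible}.
\end{equation}

\begin{lemma}\label{l:regular}
On $G\cap A_{h_t}$ the origin is a bottom, $S_0\subset B(0,Ch)$, $\pi(S_0)\le CK$, and:
\begin{itemize}
\item[(i)] each $x\in D\cap\cI$ is joined to $0$ or to $D^c$ by an open path in $\{V<V(x)+C_3K\}$;
\item[(ii)] $c|D|^{-1}\ee^{\beta h_t}\le R_0\le CK\ee^{\beta\min_iV(z_i)}\le CK\ee^{\beta(h+K)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claims follow from Lemmas \ref{l:valley} and \ref{l:thin}(i).

(i) Let $y=V(x)+C_3K$ and suppose that $S_x(y)\subset D$. Its contour contains a dual path from level $V(x)$ to level $y-1$. By Lemma \ref{l:thin}(i), $V(x)\ge-(C_0+2)K$ and $y\le h+3K$. If $C_3$ is large, $y':=V(x)+C_3K/2$ then lies in $[C_2K,h_t]$, and Lemma \ref{l:thin}(ii) gives $S_x(y')=S_0(y')$.

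(ii) For the lower bound, use the test function $\ind_{S_0}$. For the upper bound, consider the dual clusters of $a_1$ and $a_2$ in $\omega$ after removal of the slit edges. They are disjoint, and lie in $\cC_1$ and $\cC_2$ respectively. Let $\cC$ be the one whose highest vertex is lower. It does not enclose the other, so the circuit of $\Z^2$ along its outer boundary contains $[0,-\up]$. The edges of this circuit are open or lie on the ray. Follow it from $0$, away from $[0,-\up]$, until it first returns to the ray, at a vertex $x$. This is an open path within distance $1$ of $\cC$. By \eqref{e:cone} it has at most $CK$ edges per unit of height, so its resistance is at most $CK\ee^{\beta\min_iV(z_i)}$. The vertex $x$ is lower than $0$, so (i) joins it to $D^c$ below level $C_3K$. By \eqref{e:path} this adds a resistance $t^{o(1)}$.
\end{proof}

We call a bottom \emph{regular} if the environment seen from it satisfies the conclusions of Lemma \ref{l:regular} that do not involve the $z_i$. By Lemma \ref{l:glue} and \eqref{e:good}, a given vertex is a bottom with probability at most $t^{-\gamma}h^C$. It is a non-regular bottom with negligible probability.

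\subsection{The exponential law}

\begin{lemma}\label{l:time}
Let $0$ be a regular bottom and $x\in D\cap\cI$. Let $T_D$ be the exit time of $D$. Each of the following has expectation at most $t^{2/3}$ under $P_{x,\omega}$:
\begin{itemize}
\item the hitting time of $\{0\}\cup D^c$;
\item the time between the last visit to $0$ before $T_D$, if any, and $T_D$;
\item $|T_D-\pi(S_0)\cL_0/\pi(0)|$.
\end{itemize}
Moreover $P_{0,\omega}(\pi(S_0)\cL_0/\pi(0)>u)=\ee^{-(1+o(1))u/Z_0}$, uniformly in $\omega$ and $u\ge t/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:regular}(i) and \eqref{e:path}, the walk killed on $\{0\}\cup D^c$ and started from any $y\in D\cap\cI$ visits $y$ at most $t^{o(1)}$ times on average. After its last visit to $0$ the walk is a Doob transform of this killed walk, and has the same Green function on the diagonal. Summing over $y$ gives the first two bounds.

Let $S'$ be the set of $y\in D\cap\cI$ joined to $0$ in $D\cap\{V<V(y)+C_3K\}$. For $y\notin S'$ we have $E_{x,\omega}[\cL_y]\le t^{o(1)}$. For $y\in S'$ we have $V(y)\ge0$, $\pi(y)r(y)\le t^{o(1)}$ and $\pi(y)R_0\le t^{1+o(1)}$. So \eqref{e:kac} gives
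\[
E_{x,\omega}\big|\cL_y-\pi(y)\cL_0/\pi(0)\big|\le t^{1/2+o(1)}.
\]
The sets $S'$ and $S_0$ agree below level $h_t-C_3K$, hence $|\pi(S')-\pi(S_0)|R_0\le t^{o(1)}$. Summing over $y$ gives the third bound. Finally, under $P_{0,\omega}$ the variable $\cL_0$ is geometric with mean $\pi(0)R_0=t^{1+o(1)}$, and $\pi(S_0)/\pi(0)\le CK$.
\end{proof}

\subsection{The mouth}

\begin{lemma}\label{l:mouth}
On $G\cap A_{h_t}$, fix a cup of height $h_t$ and let $x\in\cI$.
\begin{itemize}
\item[(i)] If $V(x)\le h-K^2$, then $|\psi(x)-\ind_{\{x\text{ is inside the cup}\}}|\le\ee^{-K}$.
\item[(ii)] If $|V(x)-h|\le K^2$ and $|x-z_i|\ge K^{13}$ for $i=1,2$, then
\[
|\psi(x)-\ind_{\{\phi(z_1)<\phi(x)<\phi(z_2)\}}|\le2\ee^{-K}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $x\in D$.

(i) The path of Lemma \ref{l:regular}(i) stays below level $h_t$. So it leads to $0$ if $x$ is inside the cup, and to $D^c$ otherwise. Apply \eqref{e:path} to $\psi$, using $\cE(\psi)\le C|D|\ee^{-\beta h_t}$.

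(ii) By \eqref{e:cone}, the part of $\cC_i$ above level $h-6K^2$ lies within distance $CK^2$ of $z_i$. The rectangle $x+U_L$ has diameter $O(K^{12})$, so $\omega=\omega_0$ on its neighborhood. With probability at least $1-\ee^{-K}$ the walk leaves it at a point $x'$ with $h-6K^2\le V(x')\le h-K^2$. Each $\Lambda_i$ crosses the level of $x'$, and does so only near $z_i$. Hence $x'$ is inside the cup exactly when $\phi(z_1)<\phi(x)<\phi(z_2)$, and (i) concludes. If the rectangle meets $D^c$, the indicator vanishes and killing only decreases $\psi$.
\end{proof}

\subsection{The two tips}
Consider a wall that is infinite downwards, with tip at a fixed dual vertex $z$. It has a final piece with weight $\nu_{\rm fi}$, preceded by i.i.d.\ pieces of law $\nu$. Impose it, as in step (1), on an independent configuration of law $P$. Let $\rho$ be the resulting finite measure.

A self-avoiding path in the wall from infinity to $z$, continued by the half-line $z+\mathbb R_+\up$, cuts the plane in two. Let $\chi$ be the indicator of one side. Let $\cE_K$ be the part of $\cE$ carried by the edges that touch $B(z,2K^{13})$ and lie below level $V(z)+K^2/2$. Define
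\[
Q_K:=\ee^{\beta V(z)}\min\{\cE_K(f):\ f=\chi\text{ outside }B(z,2K^{13})\}.
\]
This does not depend on the side. It does not depend on the path either, since changing the path only changes $\chi$ on open clusters enclosed by the wall. So $Q_K$ is a local function of the wall and of the configuration near the tip, and it is also defined for long finite walls. Replacing $\cE_K$ by $\cE$ changes $Q_K$ by $O(\ee^{-cK^2})$ and makes it nonincreasing in $K$. Thus $Q:=\lim_{K\to\infty}Q_K$ exists.

Let $\Sigma$ be the sum of $\ee^{\beta(V(x)-V(z))}$ over the vertices $x$ of the wall. It has moments of all orders under $\rho$, and it decreases with $\beta$. We have
\begin{equation}\label{e:Q}
(4\Sigma)^{-1}\le\ee^{\beta\alpha/2}Q_K\le(1-\ee^{-\beta\alpha})^{-1}.
\end{equation}
For the upper bound take $f=\chi$. For the lower bound use the open path along the outer boundary of the wall. It joins the two sides and has resistance at most $4\Sigma\,\ee^{\beta(V(z)+\alpha/2)}$.

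Let $y_0:=\lfloor h-K^{15}\rfloor$. On $G_0$, define $W:=W_{y_0}$ and $M:=M_{y_0}$ as in Section \ref{s:width}. Let $Q^i$ be the value of $Q_K$ for the wall $\cC_i$ imposed on $\omega_0$.

\begin{lemma}\label{l:Z}
On $G\cap A_{y_0}\cap\{W\ge K^{16}\}$ the event $A_{h_t}$ holds and, uniformly,
\[
\frac1{Z_0}=\frac{1+o(1)}{M}\Big(Q^1\ee^{-\beta V(z_1)}+Q^2\ee^{-\beta V(z_2)}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{e:cone}, the walls are at distance at least $cK^{16}$ from each other above level $y_0-2K$. Lemma \ref{l:valley}(iii) gives $A_{h_t}$, and its proof extends $\Lambda_i$ up to $z_i$. Near $z_i$, the configuration $\omega$ is the wall $\cC_i$ imposed on $\omega_0$. Continue $\Lambda_i$ by $z_i+\mathbb R_+\up$, and let $\chi$ be the indicator of the side of the resulting curve that contains $0$. By Lemma \ref{l:valley}(ii), $\pi(S_0)=(1+o(1))M$. It remains to estimate $1/R_0$.

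For the upper bound, take the function equal to the local minimizers in the two balls $B(z_i,2K^{13})$ and to $\chi$ elsewhere, and set it to $0$ above level $h+K^2$. Its energy is at most $\sum_iQ^i\ee^{-\beta V(z_i)}+C|D|\ee^{-\beta(h+K^2/3)}$. The last term is $o(1/R_0)$ by Lemma \ref{l:regular}(ii).

For the lower bound, let $f$ be $(\psi-2\ee^{-K})/(1-4\ee^{-K})$ truncated to $[0,1]$ on $\cI$. On a finite open cluster, let $f=\chi$ if $\chi$ is constant there, and $f=0$ otherwise. Then reset $f$ to $\chi$ above level $h+K^2$. By Lemmas \ref{l:mouth} and \ref{l:thin}(i), $f=\chi$ outside the two balls. Hence $\sum_iQ^i\ee^{-\beta V(z_i)}\le(1-4\ee^{-K})^{-2}\cE(\psi)$.
\end{proof}

Let $\mathfrak m$ be Lebesgue measure if $\vec\ell$ is irrational, and $d$ times the counting measure on $V(a_1)+d\Z$ if $\vec\ell$ is rational. Define
\begin{equation}\label{e:Psi}
\Psi(w):=\frac1\mu\iint\ee^{-\zeta x/2}\exp\big(-wQ\ee^{-\beta x}\big)\,\mathfrak m(\mathrm dx)\d\rho,\qquad w>0.
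\end{equation}
By \eqref{e:Q} and the inequality $u\ee^{-u}\le\ee^{-u/2}$,
\begin{equation}\label{e:Psibound}
cw^{-\gamma/2}\le\Psi(w)\le Cw^{-\gamma/2},\qquad|w\Psi'(w)|\le\Psi(w/2).
\end{equation}
The constants can be chosen uniformly in $\beta\ge1$.

\begin{lemma}\label{l:renewal}
Start from a dual vertex $s$, and attach $k$ irreducible pieces and a final piece with tip $z$. Let $G'$ be the event that these pieces have diameter at most $K$ and that $h_t\le V(z)\le h+K$. Uniformly for $|V(s)-y_0|\le2K$ and $|\log(w/t)|\le C\log\log h$,
\[
\sum_{k\ge0}\int_{G'}\ee^{-\zeta V(z)/2}\exp\big(-wQ_K\ee^{-\beta V(z)}\big)\d\nu^{\otimes k}\d\nu_{\rm fi}\d P=(1+o(1))\Psi(w).
\]
\end{lemma}

\begin{proof}
Let $x_0:=\beta^{-1}\log w$ and $F(x,Q):=\ee^{-\zeta x/2}\exp(-Q\ee^{-\beta x})$. Realize the pieces as the top $k+1$ pieces of a wall under $\rho$. On $G'$ this does not change $Q_K$. Let $x_k$ be the corresponding value of $V(z)-x_0$. The sum equals
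\[
w^{-\gamma/2}\int\sum_k\ind_{G'}F(x_k,Q_K)\d\rho .
\]
The sequence $(x_k)$ increases by steps larger than $1/2$. So $\sum_k|f(x_k)|\le3\|f\|$ for any $f$, where $\|f\|:=\sum_{j\in\Z}\sup_{[j,j+1]}|f|$. By \eqref{e:Q}, $\|\sup_KF(\cdot,Q_K)\|\le C\Sigma^{\gamma/2}$, which is integrable.

Dropping the condition on the diameters changes the integral by $O(h^C\ee^{-cK})$. Dropping the condition on $V(z)$ changes it by $o(1)$, because $h_t-x_0\to-\infty$ and $h+K-x_0\to\infty$. By dominated convergence, $\int\|F(\cdot,Q_K)-F(\cdot,Q)\|\d\rho\to0$. So we may replace $Q_K$ by $Q_{K'}$, with $K'$ fixed and large, at the price of an arbitrarily small error.

Now $Q_{K'}$ depends only on the underlying configuration and on a bounded number of top pieces. Given these, the remaining increments of $(x_k)$ are i.i.d.\ with the law of $V(\eta)$. This law is non-arithmetic if $\vec\ell$ is irrational, and has span $d$ otherwise. Since $V(s)-x_0\to-\infty$, the key renewal theorem \cite[Section XI.1]{Fe} and dominated convergence give the result.
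\end{proof}

\section{Proof of Theorems \ref{t:tail} and \ref{t:main}}\label{s:proof}

\subsection{Reduction to one deep valley}
Fix a small $\eps>0$ and put $n:=h^{21}$. Let $\mathcal N$ be the number of $k\ge1$ such that $V(X_{\tau_k})\in[-2n,-n]$ and $\tau_{k+1}-\tau_k>t$. By Lemma \ref{l:regen} and the elementary renewal theorem,
\begin{equation}\label{e:N}
\bE[\mathcal N]=(1+o(1))\,\bP(T>t)\,\frac n{\bar x\cdot\vec\ell}.
\end{equation}
Let $J_+:=[-2n-N,-n]$ and $J_-:=[-2n,-n-N]$, and define
\[
\Sigma_\pm(u):=\sum_{b:\,V(b)\in J_\pm}\bE\big[\ee^{-u/Z_b};\ b\text{ is a regular bottom visited by }X\big].
\]

\begin{lemma}\label{l:reduc}
Up to negligible terms, $\Sigma_-((1+2\eps)t)\le\bE[\mathcal N]\le\Sigma_+((1-2\eps)t)$.
\end{lemma}

\begin{proof}
At most $Cn$ blocks start above level $-3n$. One of them has $\Delta_k>N$ with probability at most $Cn\exp(-ch^{10/9})$. By the Cauchy--Schwarz inequality, this event contributes a negligible amount to all three expectations. Outside it only $h^C$ vertices are involved, so we may take union bounds over them. In particular we may assume that all bottoms among them are regular.

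Suppose that $B(x,N)$ contains no bottom. Then no set $S_y(V(y)+h_t+1)$ with $y\in\cI$ is contained in this ball, since its lowest vertex would be a bottom by Lemma \ref{l:cup}. By \eqref{e:path}, the mean exit time of the ball is at most $CN^4\ee^{\beta h_t}\le t/h^2$ from every starting point in $\cI$. So the exit time exceeds $t$ with probability at most $\ee^{-ch^2}$.

Suppose instead that $B(x,N)$ contains a regular bottom $b$. This has probability at most $t^{-\gamma}h^C$. The three quantities of Lemma \ref{l:time}, for the walk from $x$ in $b+D$, are smaller than $\eps t/2$ except with quenched probability $O(t^{-1/3})$.

Apply these facts at the first visit to each $x$. Outside an event of negligible probability, a block that visits no bottom lasts at most $t$. A block that visits a bottom $b$ contains all the visits to $b$, and its duration is within $\eps t$ of $\pi(S_b)\cL_b/\pi(b)$.

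A block cannot visit two regular bottoms $b\ne b'$. Indeed, Lemma \ref{l:regular}(i) for $b$ and the inclusion $S_{b'}\subset B(b',Ch)$ would give $b\in S_{b'}$. By symmetry $b'\in S_b$, so each would be lower than the other. We conclude by the last statement of Lemma \ref{l:time}, applied at the first visit to $b$.
\end{proof}

\subsection{Counting the visited valleys}
Let $Y_b$ be the first position of the walk in $\{V\le V(b)+h+K^2\}$. The next lemma shows that a valley is met at a rate equal to the width of its mouth.

\begin{lemma}\label{l:flux}
For every interval $I$ of length $|I|$,
\[
\sum_{b:\,V(b)\in J_\pm}\bP\big(\phi(Y_b-b)\in I\big)=|I|\,|J_\pm|+O(n+|I|).
\]
\end{lemma}

\begin{proof}
Fix the trajectory. If $V(b)+h+K^2\in[V(X_{\tau_{k+1}}),V(X_{\tau_k}))$, then $|Y_b-X_{\tau_k}|\le\Delta_k$. Replacing $Y_b$ by $X_{\tau_k}$ for these $b$ changes the count by $O(\Delta_k^2)$. We are then counting lattice points in a stack of parallelograms of width $|I|$. The stack has area $|I||J_\pm|$, and its boundary meets $O(|I|+\sum_k\Delta_k)$ unit squares. Only the indices $k\le Cn$ occur, so we conclude by taking expectations.
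\end{proof}

Let $f_u(m):=u^\gamma\Psi(u/m)^2$ and $c_1:=|\nu_{\rm in}|^2\ee^{-\zeta\alpha/2}$. By \eqref{e:Psibound}, Proposition \ref{p:width} applies to $f_u/C$, uniformly in $u$. Hence $\cB(f_u)$ is continuous in $u$. It is also bounded away from $0$ and $\infty$, because $cm^\gamma\le f_u(m)\le Cm^\gamma$, $M_y\ge\ee^{-\beta\alpha/2}$ and $\cB(1)>0$.

\begin{proposition}\label{p:sum}
Uniformly for $u\in[t/2,2t]$, we have $\Sigma_\pm(u)=(1+o(1))\,c_1n\,u^{-\gamma}\cB(f_u)$.
\end{proposition}

\begin{proof}
At most $Ch$ blocks meet the levels between $Y_b$ and $b$. If they have diameter at most $N$, a walk that visits $b$ stays in $b+D$ from $Y_b$ until this visit. Up to negligible terms, we may thus restrict the sum to $|b|\le CnN$ and replace the indicator of a visit to $b$ by $\psi(Y_b-b)$, computed in the environment translated by $-b$. For each $b$, we realize this translated environment as in Section \ref{s:walls}. By \eqref{e:good} we may restrict to $G$.

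Let $I_+$ be the $K^{14}$-neighborhood of the segment with ends $\phi(z_1)$ and $\phi(z_2)$, and let $I_-:=[\phi(z_1)+K^{14},\phi(z_2)-K^{14}]$. Fix a small $\delta>0$. On $G_0\cap A_{y_0}$ set
\begin{align*}
F_\pm&:=\ind_{\{W\ge K^{16}\}}\prod_{i=1,2}\exp\Big(-(1\mp\delta)\frac uM\,Q^i\ee^{-\beta V(z_i)}\Big),\\
F_0&:=\ind_{\{|W|<K^{16}\}}\prod_{i=1,2}\exp\big(-ctK^{-2}\ee^{-\beta V(z_i)}\big),
\end{align*}
and let these variables vanish elsewhere. Recall that $W\ge-CK$ on $G\cap A_{y_0}$. Lemmas \ref{l:regular}, \ref{l:mouth} and \ref{l:Z} give, on $G$ and with $x=Y_b-b$,
\[
\ind_{\{\phi(x)\in I_-\}}F_--2\ee^{-K}\le\ind_{A_{h_t}}\psi(x)\,\ee^{-u/Z_0}\le\ind_{\{\phi(x)\in I_+\}}(F_++F_0)+2\ee^{-K}.
\]
By \eqref{e:good}, the terms $2\ee^{-K}$ contribute a negligible amount, and so does the event $G_0\setminus G$.

The variables $I_\pm,F_\pm,F_0$ depend only on the walls and on $\omega_0$ below level $h+2K^2/3$. On $G_0$, the walk up to $Y_b$ only uses edges of $\omega_0$ that touch $\{V>h+K^2\}$. These two sets of data are independent under the unconditioned law. The walk reaches $Y_b$ inside a finite cluster with probability at most $\ee^{-cn}$, so the conditioning in $\bP$ affects this factorization by a negligible amount. We can therefore sum over $b$ by Lemma \ref{l:flux}. By \eqref{e:cone}, $|I_\pm|=(1+o(1))W$ when $W\ge K^{16}$, and $|I_+|\le CK^{16}$ when $|W|<K^{16}$. Up to negligible terms, we get
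\begin{equation}\label{e:sandwich}
(1-o(1))\,\mathbf E[WF_-]\le\frac{\Sigma_\pm(u)}n\le(1+o(1))\,\mathbf E[WF_+]+CK^{16}\,\mathbf E[F_0].
\end{equation}

We now expand both walls by \eqref{e:OZ} and cut them at $s_i(y_0)$. Since $a_1+a_2=-\up$, the lower parts are weighted by $c_1\hP$, and each upper part carries the factor $\ee^{-\zeta V(z_i)/2}$. Summing over the levels of the tips and using Proposition \ref{p:width},
\[
K^{16}\,\mathbf E[F_0]\le CK^{16}\,\hP(A_{y_0})\,(tK^{-2})^{-\gamma}=o(t^{-\gamma}).
\]
When $W\ge K^{16}$, the variables $Q^1$, $Q^2$ and $(\ind_{A_{y_0}},M)$ involve disjoint parts of $\omega_0$. Lemma \ref{l:renewal} then applies to each upper part, and gives
\[
\mathbf E[WF_\pm]=(c_1+o(1))\,\hE\big[W\,\Psi((1\mp\delta)u/M)^2;\ A_{y_0},\ W\ge K^{16}\big]+o(t^{-\gamma}).
\]
The last term accounts for dropping the bound on the diameters of the lower pieces. Removing the condition $W\ge K^{16}$ costs $O(K^Ch^{-1/5}t^{-\gamma})$ by Proposition \ref{p:width}. The same proposition now yields
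\[
\mathbf E[WF_\pm]=(c_1+o(1))\,((1\mp\delta)u)^{-\gamma}\,\cB(f_{(1\mp\delta)u}).
\]
By \eqref{e:Psi}, $f_u$ does not depend on $u$ if $\vec\ell$ is irrational, and $f_{\ee^{\beta d}u}=f_u$ if $\vec\ell$ is rational. So $\cB(f_u)$ is uniformly continuous in $\log u$, and we may let $\delta\to0$ in \eqref{e:sandwich}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{t:tail}}
Combine \eqref{e:N}, Lemma \ref{l:reduc} and Proposition \ref{p:sum}, and let $\eps\to0$. We obtain the tail estimate with
\begin{equation}\label{e:Theta}
\Theta(u)=(\bar x\cdot\vec\ell\,)\,c_1\,\cB(f_u).
\end{equation}
This function has the stated periodicity. For irrational $\vec\ell$ it is the constant
\begin{equation}\label{e:const}
\bar\Theta=(\bar x\cdot\vec\ell\,)\,c_1\Big(\frac{\Gamma(\gamma/2)}{\beta\mu}\int Q^{-\gamma/2}\d\rho\Big)^2\lim_{y\to\infty}\hE[W_yM_y^\gamma;A_y].
\end{equation}

Now let $\vec\ell$ be rational and let $\beta\to\infty$. Recall that $\hP$, $\rho$, $W_y$ and $A_y$ do not depend on $\beta$. The levels of dual vertices and of midpoints of edges lie in $\frac d2\Z$. For fixed $y$, we therefore have $\beta^{-1}\log M_y\to-m$ on $A_y$, for some random $m\in\frac d2\Z$. By \eqref{e:Q}, $\beta^{-1}\log Q\to-\alpha/2\in\frac d2\Z$. For $0<\theta<d/2$, dominated convergence gives
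\[
\Psi(\ee^{\beta\theta}/M_y)\longrightarrow\frac{|\rho|}\mu\int_{x>\theta+m-\alpha/2}\ee^{-\zeta x/2}\,\mathfrak m(\mathrm dx),
\]
and this limit does not depend on $\theta$. The convergence in Proposition \ref{p:width} and the bounds \eqref{e:Psibound} are uniform in $\beta\ge1$. So the values of $\ee^{-\zeta\theta}\cB(f_{\ee^{\beta\theta}})$ at $\theta=d/6$ and $\theta=d/3$ differ by $o(1)$, and they stay bounded away from $0$. Thus
\[
\Theta(\ee^{\beta d/3})/\Theta(\ee^{\beta d/6})\longrightarrow\ee^{\zeta d/6}>1,
\]
and $\Theta$ is not constant for large $\beta$. \qed

\subsection{Proof of Theorem \ref{t:main}}
Here $n$ is again a time. Let $k(n):=\max\{k:\tau_k\le n\}$, so that $\{k(n)\ge m\}=\{\tau_m\le n\}$. By Lemma \ref{l:regen} and Kolmogorov's inequality,
\[
\max_{j\le\tau_m}|X_j-k(j)\bar x|=O(\sqrt m)\quad\text{in probability}.
\]
In every regime this error is of smaller order than the normalization. So it suffices to invert a limit theorem for $\tau_m$, which is, apart from its first term, a sum of i.i.d.\ copies of $T$. We use the classical criteria of \cite[Chapters VII, IX and XVII]{Fe} together with Theorem \ref{t:tail}.

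Let $\Theta$ be constant. For $\gamma<1$, the process $m^{-1/\gamma}\tau_{\lfloor m\cdot\rfloor}$ converges to the subordinator with Laplace exponent $\bar\Theta\Gamma(1-\gamma)u^\gamma$. This subordinator is strictly increasing, so the inverses converge locally uniformly. For $1<\gamma<2$,
\[
m^{-1/\gamma}(\tau_m-m\bE[T])\longrightarrow(-\bar\Theta\Gamma(1-\gamma))^{1/\gamma}\mathcal S_\gamma .
\]
Whenever $1<\gamma\le2$, inversion shows that $X_n-nv$ has the same normalized limits as $-(\tau_m-m\bE[T])v$ with $m=\lfloor n/\bE[T]\rfloor$.

The next two cases hold for every $\vec\ell$. For $\gamma=1$ we have $\bE[T\wedge t]\sim\bar\Theta\log t$. Hence $\tau_m/(m\log m)\to\bar\Theta$ in probability, and $\tau_m/m\to\infty$ almost surely. For $\gamma=2$ we have $\bE[T^2;T\le t]\sim2\bar\Theta\log t$. Hence $(\tau_m-m\bE[T])/\sqrt{\bar\Theta m\log m}$ is asymptotically standard normal.

Finally let $\vec\ell$ be rational. If $u_k\sim s\ee^{\beta dk}$, then $u_k^\gamma\,\bP(T>u_kx)\to\Theta(sx)x^{-\gamma}$, and this quantity is bounded by $Cx^{-\gamma}$. The criterion for triangular arrays gives the two subsequential limits. If $\gamma<1$ and $X_n/n^\gamma$ converges in law, then so does $m^{-1/\gamma}\tau_m$, by inversion. This forces $t^\gamma\bP(T>t)$ to converge, which Theorem \ref{t:tail} excludes for large $\lambda$. \qed

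\section{Appendix: proof of Lemma \ref{l:regen}}

At a fresh time $m$, the only edge that touches both $\{X_0,\dots,X_{m-1}\}$ and $\{X_m\}\cup\{V<V(X_m)\}$ is the open edge $[X_{m-1},X_m]$. Work under the unconditioned annealed law, given the trajectory up to time $m$. On the event that $m$ is a regeneration time, the future then has the law of a walk from $0$, with $[\up,0]$ conditioned to be open, on the event that it stays in $\{V<0\}$ at all positive times.

This last event has probability $q>0$. Indeed, by transience, $V(X_n)$ attains its maximum for a last time. So, with positive probability, a walk stays strictly below its starting point. Opening $[\up,0]$ only changes the probability of its first step, by a bounded factor. Once the $\tau_k$ are known to be finite, the independence statement follows by decomposing over the path up to $\tau_k$, as in \cite{SZ}. The law of the walk after $\tau_1$ is bounded by a multiple of $\bP$. So it remains to bound $\Delta_0$.

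Apply \eqref{e:FH} successively with sizes $L,L+1,L+2,\dots$, each time from the previous exit point. At step $j$ there are at most $(L+j)^C$ possible exit points. A union bound gives $\bP(\sup_nV(X_n)\ge L)\le C\ee^{-cL}$. Hence, outside an event of probability $C\ee^{-cL}$, the walk leaves $U_{L^3}$ through its lower side, and it never rises by $L$ after its first visit to a point of $U_{L^3}$.

For $1\le j\le L^2/3-2$, start a trial at the first position $x$ of the walk in $\{V\le-3jL\}$. The trial fails if the next two steps are not both $-\up$. It also fails if the walk then returns to $\{V\ge V(x-2\up)\}$ before it enters $\{V\le-3(j+1)L\}$. The two edges below $x$ touch no earlier position. So, under the unconditioned annealed law and given the past, a trial fails with probability at most $1-(p/4)^2q$. Thus all trials fail with probability at most $C\ee^{-cL^2}$. Outside the exceptional event above, a trial that does not fail gives a regeneration time before the walk leaves $U_{L^3}$. Therefore $\bP(\Delta_0>CL^{18})\le C\ee^{-cL}$. \qed

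\begin{thebibliography}{99}
\bibitem{AK} Y. Aoun and K. Khettabi, Non-perturbative finite connectivities in supercritical Bernoulli percolation on $\Z^d$ with $d\ge3$, arXiv:2610.08682.
\bibitem{BD} M. Barma and D. Dhar, Directed diffusion in a percolation network, \emph{J. Phys. C} 16 (1983).
\bibitem{BF} G. Ben Arous and A. Fribergh, Biased random walks on random graphs, arXiv:1406.5076.
\bibitem{BFGH} G. Ben Arous, A. Fribergh, N. Gantert and A. Hammond, Biased random walks on Galton--Watson trees with leaves, \emph{Ann. Probab.} 40 (2012).
\bibitem{BGP} N. Berger, N. Gantert and Y. Peres, The speed of biased random walk on percolation clusters, \emph{Probab. Theory Related Fields} 126 (2003).
\bibitem{BC} A. Bowditch and D. Croydon, Biased random walk on supercritical percolation: anomalous fluctuations in the ballistic regime, \emph{Electron. J. Probab.} 27 (2022).
\bibitem{CI} M. Campanino and D. Ioffe, Ornstein--Zernike theory for the Bernoulli bond percolation on $\Z^d$, \emph{Ann. Probab.} 30 (2002).
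\bibitem{CIL} M. Campanino, D. Ioffe and O. Louidor, Finite connections for supercritical Bernoulli bond percolation in 2D, \emph{Markov Process. Related Fields} 16 (2010).
\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik, Fluctuation theory of connectivities for subcritical random cluster models, \emph{Ann. Probab.} 36 (2008).
\bibitem{ESTZ} N. Enriquez, C. Sabot, L. Tournier and O. Zindy, Stable fluctuations for ballistic random walks in random environment on $\Z$, arXiv preprint (2010).
\bibitem{ESZ} N. Enriquez, C. Sabot and O. Zindy, Limit laws for transient random walks in random environment on $\Z$, \emph{Ann. Inst. Fourier} 59 (2009).
\bibitem{Fe} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.
\bibitem{FH} A. Fribergh and A. Hammond, Phase transition for the speed of the biased random walk on the supercritical percolation cluster, \emph{Comm. Pure Appl. Math.} 67 (2014); arXiv:1103.1371.
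\bibitem{FH2} A. Fribergh and A. Hammond, Mass gap for finite connections in supercritical percolation, arXiv:2611.31981.
\bibitem{FK} A. Fribergh and D. Kious, Scaling limits for sub-ballistic biased random walks in random conductances, \emph{Ann. Probab.} 46 (2018).
\bibitem{Ha} A. Hammond, Stable limit laws for randomly biased walks on supercritical trees, \emph{Ann. Probab.} 41 (2013).
\bibitem{LM} J.-E. L\"ubbers and M. Meiners, The speed of critically biased random walk in a one-dimensional percolation model, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.
\bibitem{Sz} A.-S. Sznitman, On the anisotropic walk on the supercritical percolation cluster, \emph{Comm. Math. Phys.} 240 (2003).
\bibitem{SZ} A.-S. Sznitman and M. Zerner, A law of large numbers for random walks in random environment, \emph{Ann. Probab.} 27 (1999).
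\end{thebibliography}

\end{document}
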